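\documentclass{amsart}
\usepackage{amsmath,amssymb,geometry}

\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]

\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\df}{\operatorname{def}}
\newcommand{\vot}{\mathbin{\overline{\otimes}}}

\title[The isomorphic Connes--Kirchberg problem]{On the isomorphic form of a question of\\ Connes and Kirchberg}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Grothendieck's theorem, noncommutative $L_p$-spaces, finite representability, Connes embedding problem}

\begin{document}

\begin{abstract}
We construct continuum many $\mathrm{II}_1$ factors, no two of which are isomorphic as Banach spaces. For finite $p\neq 2$ and finite $q$, the $L_p$-space of one of them is never crudely finitely representable in the $L_q$-space of another, nor in the Schatten class $S_q$. In particular, Kirchberg's finite representability conjecture fails with every constant. The same construction gives a completely bounded operator on $\ell_p$ which is unbounded on $\ell_p(L_p(\cM))$ for a $\mathrm{II}_1$ factor $\cM$. It also shows that Blecher's matricial Grothendieck conjecture cannot be repaired, either with the maximal tensor norm or with any computable norm.
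\end{abstract}

\maketitle

\section{Introduction and main results}

Two facts about $L_1$-spaces run through Grothendieck's R\'esum\'e \cite{Gr}. The first is elementary: every finite-dimensional subspace of an $L_1$-space embeds almost isometrically into $\ell_1$, so that inequalities involving finitely many vectors need only be checked there. The second is the fundamental theorem, which describes $\ell_1\otimes_\epsilon\ell_1$ in terms of Hilbert space, up to a universal constant. We study what becomes of these two facts in the noncommutative theory if one is prepared, as in the R\'esum\'e, to lose a constant.

The fundamental theorem was extended to C*-algebras by Pisier and Haagerup \cite{Pi78,Ha85}, and to jointly completely bounded forms by Pisier--Shlyakhtenko and Haagerup--Musat \cite{PS,HM08}. Blecher \cite{Bl} had conjectured a version with matrix coefficients. On $M_k\otimes\ell_1\otimes\ell_1$ there are three natural norms,
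\[
\|w\|_{\min}\le \|w\|_{\max}\le \|w\|_{\mu},
\]
obtained by replacing the two unit vector bases by two families of contractions which, respectively, act on different tensor factors, $*$-commute, or commute. For $k=1$ they are equivalent, by Grothendieck's theorem. Blecher's conjecture predicted equivalence uniformly in $k$, and it was refuted by Araiza, Junge and Palazuelos.

\begin{theorem}[\cite{AJP}]
The identity map $\ell_1\otimes_{\max}\ell_1\to\ell_1\otimes_\mu\ell_1$ is not completely bounded.
\end{theorem}

This leaves an obvious candidate for a corrected conjecture, namely that $\min$ and $\max$ are equivalent. Their \emph{equality} is one of the forms of the embedding problem of Connes \cite{Co,Ki,Pi20}. It was disproved in \cite{JNVWY}, and further counterexamples appear in \cite{Lin,ALT,GYZ}. Our first result excludes this correction, together with all computable ones. We write $C$ for the column space.

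\begin{theorem}\label{thm:tensor}
There are $c,\delta>0$ such that for every $n$ some nonzero $w\in C\otimes\ell_1^n\otimes\ell_1^n$ satisfies
\[
\|w\|_{\max}\ge c\,n^{\delta}\,\|w\|_{\min}.
\]
Moreover, for no constant $K$ is there an algorithm which, given $w\in C\otimes\ell_1\otimes\ell_1$ with finitely many nonzero coefficients, all rational, returns a rational $t$ with $t\le\|w\|_{\min}\le Kt$.
\end{theorem}

Mere unboundedness for matrix coefficients is not surprising, since a parallel repetition of the separating game of \cite{JNVWY} can take the place of the CHSH game in \cite{AJP}. Our proof is different. It comes from an inequality with \emph{scalar} coefficients, and this lets us address the first of Grothendieck's two facts.

For a finite-dimensional normed space $F$ and a Banach space $Y$, let $c_Y(F)$ be the infimum of $\|u\|\|u^{-1}\|$ over linear injections $u:F\to Y$. A Banach space $X$ is \emph{finitely representable} in $Y$ if $c_Y(F)=1$ for all finite-dimensional $F\subset X$, and \emph{crudely finitely representable} in $Y$ if these numbers are bounded.

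\begin{theorem}[\cite{Ki}; see also \cite{Oz,Pi20}]\label{thm:Ki}
A von Neumann algebra is QWEP if and only if its predual is finitely representable in the trace class $S_1$. For a $\mathrm{II}_1$ factor with separable predual, this holds if and only if it embeds into an ultrapower of the hyperfinite $\mathrm{II}_1$ factor $\mathcal R$.
\end{theorem}

So the negative answer to Connes' problem means that some noncommutative $L_1$-space cannot be modelled on matrices with distortion close to $1$. It does not say whether it can be modelled with bounded distortion, which is all that inequalities of Grothendieck type require. A related question concerns completely bounded maps on $L_p$. An operator $S$ on $\ell_p$ is completely bounded exactly when $S\otimes\mathrm{Id}$ is bounded on $\ell_p(S_p)$ \cite{Pi98}. By Junge's Fubini theorem \cite{Ju04}, a completely bounded map between $L_p$-spaces can then be tensored with the identity of $L_p(\cM)$ for every QWEP algebra $\cM$. We show that this hypothesis cannot be dropped, even at the cost of a constant.

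\begin{theorem}\label{thm:fubini}
There is a $\mathrm{II}_1$ factor $\cM$ such that, for every $1<p<\infty$ with $p\ne2$, some operator $S:\ell_p\to\ell_p$ has $S\otimes\mathrm{Id}$ bounded on $\ell_p(S_p)$ and unbounded on $\ell_p(L_p(\cM))$.
\end{theorem}

The main result of the paper says that the Schatten classes represent just one of continuum many local geometries of noncommutative $L_p$-spaces.

\begin{theorem}\label{thm:main}
There is a family $(\cM_s)_{s\in\{0,1\}^{\N}}$ of $\mathrm{II}_1$ factors with separable preduals such that the following hold whenever $s\ne t$, $1\le p<\infty$ and $p\ne2$.
\begin{enumerate}
\item[a)] $L_p(\cM_s)$ is not crudely finitely representable in $L_q(\cM_t)$ for any $1\le q<\infty$.
\item[b)] There are $c,\delta>0$, depending on $s,t,p$, such that for every $n$ some subspace $F\subset L_p(\cM_s)$ of dimension at most $n$ has $c_{L_p(\cM_t)}(F)\ge c\,n^\delta$.
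\item[c)] If $p>1$, then $L_p(\cM_s)$ is not isomorphic to a subspace of a quotient of an ultrapower of $L_p(\cM_t)$.
\item[d)] There is no bounded linear surjection from $\cM_t$ onto $\cM_s$.
\end{enumerate}
\end{theorem}

Since $L_q(\cM_t)$ contains every $S_q^d$ isometrically, $L_p(\cM_s)$ is not crudely finitely representable in any $S_q$ with $q<\infty$. In contrast, $S_p$ is crudely finitely representable in $S_1$ for $1<p<2$ \cite{Ju00}. As $L_1(\cM_s)$ embeds into the dual of $C^*(\mathbb F_\infty)$, Theorem \ref{thm:Ki} also shows that $C^*(\mathbb F_\infty)$ is not even a Banach space quotient of a C*-algebra with the weak expectation property.

Part d) is a Banach space version of McDuff's theorem \cite{Mc} that there are continuum many $\mathrm{II}_1$ factors. Linear isomorphism is a coarse relation here. All infinite-dimensional injective factors with separable predual are isomorphic to $\mathcal B(\ell_2)$ \cite{CS}, and for $p\ne2$ the separable infinite-dimensional $L_p$-spaces of hyperfinite semifinite algebras fall into thirteen classes \cite{HRS}. Other distinctions come from approximation properties \cite{LS} and, for complete isomorphisms between preduals of type $\mathrm{III}$ factors, from \cite{HM09}. Those results separate QWEP algebras from one another, so they do not concern finite representability. We know of no earlier proof that $\mathrm{II}_1$ factors with separable predual, or their $L_p$-spaces, form infinitely many isomorphism classes of Banach spaces.

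The proofs start from nonlocal games. We encode a game by a real matrix $T$ which is contractive on $\ell_p(L_p(\cQ))$ for $1<p<2$ and every tracial von Neumann algebra $\cQ$. Its norm is $1$ if the game can be won inside $\cQ$, and less than $1$ if it cannot be won there even approximately. Tensor powers of $T$ then amplify the gap. The encoding is modelled on the equality case of Clarkson's inequality, which underlies the theory of isometries \cite{Ye,RX} and Theorem \ref{thm:Ki}. It uses the hypergraphs of \cite{AFLS} and the description of correlations by positive elements of $L_2$ from \cite{LP,SV}. Amplification through a multiplicative norm is used for entangled games in \cite{DSV} and for matrix $p$-norms in \cite{BV}.

Theorems \ref{thm:tensor} and \ref{thm:fubini}, and the existence of one factor separated from the Schatten classes, rely on $\mathrm{MIP}^*=\mathrm{RE}$ \cite{JNVWY}. For the continuum of factors we combine Lin's theorem $\mathrm{MIP}^{co}=\mathrm{coRE}$ \cite{Lin} with a construction in the style of Jockusch and Soare \cite{JS}. Lin's theorem was applied to ultrapowers of $\mathrm{II}_1$ factors before, in \cite{AM}.

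\section{Preliminaries}

\subsection{Operator spaces and noncommutative $L_p$-spaces}

Let $(f_i)$ be the unit vector basis of $\ell_1$, and let $w=\sum a_{ij}\otimes f_i\otimes f_j$ be a finite sum with matrix coefficients. Then
\[
\|w\|_{\min}=\sup\Big\|\sum a_{ij}\otimes U_i\otimes U_j'\Big\|,\qquad
\|w\|_{\max}=\sup\Big\|\sum a_{ij}\otimes U_iU_j'\Big\|.
\]
The first supremum is over contractions in the matrix algebras $M_d$, $d\ge1$. The second is over contractions on a Hilbert space such that every $U_i$ commutes with every $U_j'$ and its adjoint.

A \emph{tracial algebra} is a von Neumann algebra $\cQ$ with a faithful normal tracial state $\tau$. We write $|x|^2=x^*x$ and $\|x\|_p=\tau(|x|^p)^{1/p}$, and refer to \cite{PX} for the spaces $L_p(\cQ)$. They satisfy the usual duality and complex interpolation identities, and for $p<\infty$ they have type $\min(p,2)$ and cotype $\max(p,2)$. Every $x\in L_1(\cQ)$ equals $u|x|$ for a unitary $u\in\cQ$. If $a,b\in L_2(\cQ)_+$, then $\tau(ab)\ge0$, so that $a\le b$ implies $\|a\|_2\le\|b\|_2$. We also have the Powers--St{\o}rmer inequality $\|a-b\|_2^2\le\|a^2-b^2\|_1$.

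Let $(V,\nu)$ and $(\Omega,\mu)$ be finite sets with strictly positive weights, and let $T:\C^V\to\C^\Omega$ be linear. We let $T$ act on vector-valued functions in the obvious way and put
\[
\|T\|_{p,\cQ}=\big\|T:L_p(V;L_p(\cQ))\to L_p(\Omega;L_p(\cQ))\big\|.
\]
This is a log-convex function of $1/p$. If $T^*$ is the adjoint with respect to $\nu$ and $\mu$, then $\|T^*\|_{p',\cQ}=\|T\|_{p,\cQ}$, where $1/p+1/p'=1$.

The next three results concern the Haagerup $L_p$-spaces of an arbitrary von Neumann algebra $\mathcal A$. They are needed only for the case $q\neq p$ of Theorem \ref{thm:main} a).

\begin{theorem}\label{thm:Lp}\
\begin{enumerate}
\item[a)] \textup{(Raynaud \cite{Ra})} For every ultrafilter $\mathcal U$ there is a von Neumann algebra $\mathcal A^{\mathcal U}$ such that the ultrapower $L_r(\mathcal A)_{\mathcal U}$ is isometric to $L_r(\mathcal A^{\mathcal U})$ for all $1\le r<\infty$.
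\item[b)] \textup{(Raynaud--Xu \cite{RX})} If $2<r<\infty$, a closed subspace of $L_r(\mathcal A)$ is either isomorphic to a Hilbert space or contains an isomorphic copy of $\ell_r$.
\item[c)] \textup{(Junge--Parcet \cite{JP})} If $1\le r<2$ and $\mathcal A$ is $\sigma$-finite, a closed subspace of $L_r(\mathcal A)$ containing no isomorphic copy of $\ell_r$ embeds isomorphically into $L_{r_1}(\mathcal A)$ for some $r<r_1<\infty$.
\end{enumerate}
\end{theorem}

All our amplification is done by the following lemma.

\begin{lemma}\label{lem:power}
Let $1\le p,r<\infty$ and $\lambda>0$. Let $Y$ be a Banach space, and let $A,B$ be linear maps from $\C^k$ to functions on two finite weighted sets. Suppose that $\|Az\|_{L_r(Y)}\le\lambda\|Bz\|_{L_r(Y)}$ for all $z\in Y^k$.
\begin{enumerate}
\item[a)] With product weights, $\|A^{\otimes m}z\|_{L_r(Y)}\le\lambda^m\|B^{\otimes m}z\|_{L_r(Y)}$ for all $z\in Y^{k^m}$.
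\item[b)] Let $\cN$ be a tracial algebra and let $x\in L_p(\cN)^k$ satisfy
\[
\|Ax\|_{L_r(L_p(\cN))}\ge\beta\|Bx\|_{L_r(L_p(\cN))}>0 .
\]
Then the span $F_m\subset L_p(\cN^{\vot m})$ of the $k^m$ vectors $x_{i_1}\otimes\dots\otimes x_{i_m}$ has $c_Y(F_m)\ge(\beta/\lambda)^m$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix all coordinates except the $j$-th, apply the hypothesis, raise to the power $r$ and sum over the fixed coordinates. This gives
\[
\|(A^{\otimes j}\otimes B^{\otimes(m-j)})z\|\le\lambda\|(A^{\otimes(j-1)}\otimes B^{\otimes(m-j+1)})z\|,
\]
and a) follows. For b), let $u:F_m\to Y$ be a linear injection and apply a) to $z=u(x^{\otimes m})$. Since the $L_p$-norm is multiplicative on elementary tensors, we get $\|u^{-1}\|^{-1}\|Ax\|^m\le\lambda^m\|u\|\,\|Bx\|^m$.
\end{proof}

\subsection{Games and systems of projections}

A \emph{game} $G$ consists of finite sets $I$ and $O$ of questions and answers, a rational probability distribution on $I\times I$, and a rule which accepts or rejects the answers $(a,b)$ to the questions $(x,y)$. We denote by $\omega^*(G)$ the supremum of the winning probabilities of finite-dimensional entangled strategies, and by $\omega^{co}(G)$ the supremum over commuting operator strategies. Call the set $\{(x,a),(y,b)\}$ \emph{forbidden} if $(x,y)$ has positive probability and the answers $(a,b)$ to it are rejected. A \emph{perfect strategy in a tracial algebra} $\cN$ is a family of projections $e_{x,a}\in\cN$ with $\sum_ae_{x,a}=1$ for all $x$, and $e_{x,a}e_{y,b}=0$ for all forbidden sets.

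\begin{theorem}\label{thm:mip}
There are algorithms which assign to each Turing machine $\mathsf T$ games $G_{\mathsf T}$ and $G'_{\mathsf T}$ with the following properties.
\begin{enumerate}
\item[a)] \textup{(\cite{JNVWY})} If $\mathsf T$ halts, $G_{\mathsf T}$ has a perfect strategy in a matrix algebra. Otherwise $\omega^*(G_{\mathsf T})\le\frac12$.
\item[b)] \textup{(\cite{Lin})} If $\mathsf T$ does not halt, $G'_{\mathsf T}$ has a perfect strategy in some tracial algebra. Otherwise $\omega^{co}(G'_{\mathsf T})\le\frac12$.
\end{enumerate}
\end{theorem}

The perfect strategies in both papers are synchronous, and such strategies come from traces \cite{PSSTW}. This gives the form stated here.

A \emph{system} is a pair $H=(V,\cE)$, where $V$ is a nonempty finite set of variables and $\cE$ is a family of nonempty subsets, called edges, which covers $V$. A \emph{solution} of $H$ in $\cQ$ is a family of projections $(e_v)_{v\in V}$ with $\sum_{v\in E}e_v=1$ for all $E\in\cE$. An \emph{$\eta$-solution} consists of elements $h,k_v\in L_2(\cQ)_+$ with $\|h\|_2=1$ such that, for every edge $E$,
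\begin{equation}\label{eq:approx}
\Big\|h-\sum_{v\in E}k_v\Big\|_2\le\eta,\qquad \tau(k_vk_{v'})\le\eta\quad(v,v'\in E,\ v\ne v').
\end{equation}
The \emph{defect} $\df_{\cQ}(H)\in[0,1]$ is the infimum of those $\eta$ for which an $\eta$-solution exists. By density, it is unchanged if $h$ and the $k_v$ are required to be bounded.

\begin{lemma}\label{lem:system}
From a game $G$ one can compute a system $H$ and a rational $\eta>0$ such that:
\begin{enumerate}
\item[a)] a perfect strategy for $G$ in $\cN$ gives a solution of $H$ in $\cN$;
\item[b)] if $\omega^{co}(G)\le\frac12$, then $\df_{\cQ}(H)\ge\eta$ for every tracial algebra $\cQ$;
\item[c)] if $\omega^*(G)\le\frac12$, then $\df_{M_d}(H)\ge\eta$ for every $d$.
\end{enumerate}
\end{lemma}

\begin{proof}
The variables are the pairs $(x,a)\in I\times O$ and one new variable $z_F$ for each forbidden set $F$. The edges are the sets $\{x\}\times O$, the sets $F\cup\{z_F\}$, and also $\{z_F\}$ when $|F|=1$. A perfect strategy extends to a solution by $e_{z_F}=1-\sum_{v\in F}e_v$, which proves a).

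Put $\eta=(20|I||O|^2)^{-1}$, and let $h,k_v\in\cQ_+$ be an $\eta$-solution. If $\{v,v'\}$ is forbidden, then $\tau(k_vk_{v'})\le\eta$. Indeed, for $v\neq v'$ this is part of \eqref{eq:approx}, and for $v=v'$ the two edges containing $z_F$ give $\|k_v\|_2\le2\eta$. Set
\[
\sigma_x=\sum_ak_{x,a},\qquad \xi=h+\eta1+\sum_{x\in I}|\sigma_x-h|.
\]
Then $\xi$ is invertible, $\xi\ge\sigma_x$ for all $x$, and $\|\xi\|_2\le1+(|I|+1)\eta\le1.1$. The positive operators $P_{x,a}=\xi^{-1/2}k_{x,a}\xi^{-1/2}$ satisfy $\sum_aP_{x,a}\le1$. Let the two players use them by left and right multiplication on $L_2(\cQ)$, in the state $\xi/\|\xi\|_2$, adding $1-\sum_aP_{x,a}$ to an arbitrary answer. Since $\tau(\xi P_{x,a}\xi P_{y,b})=\tau(k_{x,a}k_{y,b})$, they win on each question pair of positive probability with probability at least
\[
\frac{\tau(\sigma_x\sigma_y)-|O|^2\eta}{\|\xi\|_2^2}\ge\frac{1-3\eta-|O|^2\eta}{1.21}\ge\frac{0.8}{1.21}>\frac12 .
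\]
This proves b). If $\cQ=M_d$, the strategy is a tensor product strategy on $\C^d\otimes\C^d$, which proves c).
\end{proof}

\subsection{Effectively closed sets of characters}

Let $\Lambda$ be the free product of countably many groups of order two, with generators $g_1,g_2,\dots$, and put $\mathsf e_i=(1+g_i)/2$. Let $\mathcal X$ be the set of characters of $\Lambda$, that is, of positive definite class functions $\chi$ with $\chi(1)=1$. Let $\cN_\chi$ be the tracial algebra given by the GNS construction, and define
\[
\cM_\chi=\overline{\bigotimes_{n\in\N}}\ \big(\cN_\chi*L(\mathbb F_2)\big).
\]
The free product is a $\mathrm{II}_1$ factor (see \cite{Ue}). Hence $\cM_\chi$ is a $\mathrm{II}_1$ factor with separable predual which contains $\cN_\chi$ and satisfies $\cM_\chi\vot\cM_\chi\cong\cM_\chi$. If the variables of a system $H$ are natural numbers, we say that $\chi$ \emph{solves} $H$ when the $\mathsf e_v$ form a solution in $\cN_\chi$. Equivalently,
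\begin{equation}\label{eq:solves}
\sum_{E\in\cE}\chi\Big(\big(1-\textstyle\sum_{v\in E}\mathsf e_v\big)^2\Big)\le0 .
\end{equation}

Taking real and imaginary parts, we regard $\mathcal X$ as a compact subset of $[-1,1]^{\N}$. A \emph{condition} is a finite disjunction of inequalities $P\le0$, where each $P$ is a rational polynomial in finitely many coordinates. A subset of the cube is \emph{effectively closed} if it is defined by a recursively enumerable (r.e.) list of conditions. Finite intersections of such sets are effectively closed. So is $\mathcal X$, because positivity can be tested on the group algebra over $\mathbb Q(i)$.

\begin{lemma}\label{lem:empty}
If the sets $K_n$ are effectively closed, uniformly in $n$, then $\{n:K_n=\emptyset\}$ is r.e.
\end{lemma}

\begin{proof}
By compactness, $K_n$ is empty if and only if finitely many of its conditions have no common solution in the cube. For a given finite list this is decidable, by Tarski's theorem on real closed fields.
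\end{proof}

\begin{lemma}\label{lem:separating}
There are a system $H$ and a character $\chi$ solving it such that $\inf_d\df_{M_d}(H)>0$.
\end{lemma}

\begin{proof}
Let $H_{\mathsf T}$ be the system attached by Lemma \ref{lem:system} to the game $G_{\mathsf T}$. By Lemma \ref{lem:empty}, the set of machines $\mathsf T$ for which no character solves $H_{\mathsf T}$ is r.e. By Theorem \ref{thm:mip} a), it contains no halting machine. Since the set of non-halting machines is not r.e., some character solves $H_{\mathsf T}$ for some non-halting $\mathsf T$. Now apply Lemma \ref{lem:system} c).
\end{proof}

\section{Proof of Theorems \ref{thm:tensor} and \ref{thm:fubini}}\label{sec:T}

Both theorems rest on a single estimate, Theorem \ref{thm:T} below. Fix a system $H=(V,\cE)$. Let $\deg v$ be the number of edges containing $v$, and put
\[
\nu(v)=\frac{\deg v}{|\cE|},\qquad
\Omega=\big\{(E,\eps):E\in\cE,\ \eps\in\{\pm1\}^E\big\},\qquad
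\mu(E,\eps)=\frac{2^{-|E|}}{|\cE|}.
\]
Thus $\mu$ is a probability measure. Let $\kappa$ be the mass of its smallest atom. Define $R:\C^V\to\C^\Omega$ by
\[
(Rx)(E,\eps)=\sum_{v\in E}\eps_vx_v .
\]
Write $\mathbf 1$ for the choice of signs which are all $+1$. Let $\Pi$ be the conditional expectation on $(\Omega,\mu)$ which averages over the set $\{(E,\mathbf1):E\in\cE\}$ and does nothing elsewhere. The matrix of the system is
\[
T=\Pi R .
\]
Its adjoint is $T^*=R^*\Pi$, where
\[
(R^*g)(v)=\frac1{\deg v}\sum_{E\ni v}\widehat g(E,v),\qquad \widehat g(E,v)=\mathbb E_\eps\,\eps_v\,g(E,\eps).
\]

\begin{theorem}\label{thm:T}
Let $\cQ$ be a tracial algebra, $1\le p\le2$ and $\alpha=\min\{1-\frac1p,\frac1p-\frac12\}$. Then
\[
\|T\|_{p,\cQ}\le\Big(1-\frac{\kappa}{100}\df_{\cQ}(H)^2\Big)^{\alpha}.
\]
If $e=(e_v)$ is a solution of $H$ in a tracial algebra, then $U=Re$ takes unitary values and
\begin{equation}\label{eq:extremal}
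Te=U,\qquad T^*U=e,\qquad \|e\|_r=\|U\|_r=1\quad(1\le r<\infty).
\end{equation}
\end{theorem}

The main work is at the exponent $4$, where the norm can be expanded.

\begin{lemma}\label{lem:four}
We have $\|T^*\|_{4,\cQ}^4\le1-\frac\kappa{100}\df_{\cQ}(H)^2$.
\end{lemma}

\begin{proof}
As $\Pi$ is a contractive projection, it suffices to consider $g\in L_4(\Omega;L_4(\cQ))$ with $\|g\|_4=1$ and $\Pi g=g$. Then $h=|g(E,\mathbf1)|^2$ does not depend on $E$. Put $y=R^*g$ and $\Delta=1-\|y\|_4^4$, and define
\[
\rho_E=\mathbb E_\eps|g(E,\eps)|^2,\qquad k_{E,v}=|\widehat g(E,v)|^2,\qquad
r_E=\rho_E-\sum_{v\in E}k_{E,v},\qquad k_v=\frac1{\deg v}\sum_{E\ni v}k_{E,v}.
\]
These are positive elements of $L_2(\cQ)$. For $r_E$ this follows from the Walsh expansion of $g(E,\cdot)$. Writing $\mathbb E_E$ for the average over edges, we have
\begin{align*}
1&=\mathbb E_E\,\mathbb E_\eps\big\||g(E,\eps)|^2-\rho_E\big\|_2^2+\mathbb E_E\|\rho_E\|_2^2,\\
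\|\rho_E\|_2^2&\ge\|r_E\|_2^2+\sum_{v\ne v'\in E}\tau(k_{E,v}k_{E,v'})+\sum_{v\in E}\|k_{E,v}\|_2^2,\\
\mathbb E_E\sum_{v\in E}\|k_{E,v}\|_2^2&=\mathbb E_E\sum_{v\in E}\|k_{E,v}-k_v\|_2^2+\sum_{v\in V}\nu(v)\|k_v\|_2^2 .
\end{align*}
Also $|y_v|^2\le k_v$ by operator convexity of $x\mapsto x^*x$, so the last sum is at least $\|y\|_4^4$. Therefore $1-\Delta\le\mathbb E_E\|\rho_E\|_2^2\le1$, and
\[
\mathbb E_E\Big[\mathbb E_\eps\big\||g(E,\eps)|^2-\rho_E\big\|_2^2+\|r_E\|_2^2+\sum_{v\ne v'\in E}\tau(k_{E,v}k_{E,v'})+\sum_{v\in E}\|k_{E,v}-k_v\|_2^2\Big]\le\Delta .
\]
All terms on the left are nonnegative. Put $\gamma=(\Delta/\kappa)^{1/2}$, and note that $\Delta\le\gamma$. Every point of $\Omega$ has mass at least $\kappa$, and $1/|\cE|\ge|E|\kappa$ for every edge. Hence, for every $E$ and distinct $v,v'\in E$,
\[
\|h-\rho_E\|_2\le\gamma,\qquad\|r_E\|_2\le\gamma,\qquad\tau(k_{E,v}k_{E,v'})\le\gamma^2,\qquad\sum_{v\in E}\|k_{E,v}-k_v\|_2\le\gamma .
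\]

We must show that $\df_{\cQ}(H)\le10\gamma$, and we may assume $\gamma\le\frac1{10}$. The first of these four bounds and the estimate for $\mathbb E_E\|\rho_E\|_2^2$ give $1-2\gamma\le\|h\|_2\le1+\gamma$. So $\|h\|_2\ge0.8$ and $\|k_{E,v}\|_2\le\|\rho_E\|_2\le1.2$, whence also $\|k_v\|_2\le1.2$. It follows that
\[
\Big\|h-\sum_{v\in E}k_v\Big\|_2\le3\gamma,\qquad\tau(k_vk_{v'})\le\gamma^2+1.2\gamma\le1.3\gamma .
\]
Dividing $h$ and the $k_v$ by $\|h\|_2$, we obtain a $4\gamma$-solution.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:T}]
The map $R$ is contractive for $p=1$ by the triangle inequality, and isometric for $p=2$ by orthogonality. Hence $\|T\|_{1,\cQ}\le1$ and $\|T\|_{2,\cQ}\le1$. By duality, Lemma \ref{lem:four} is the desired estimate for $p=4/3$. Interpolation gives the other cases.

In a solution, the projections belonging to one edge are pairwise orthogonal. So each $U(E,\eps)$ is unitary, $U(E,\mathbf1)=1$ and $\widehat U(E,v)=e_v$. Thus $\Pi U=U$ and $R^*U=e$. Finally, $\|e\|_r^r=\mathbb E_E\sum_{v\in E}\tau(e_v)=1$.
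\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fubini}]
Take $H$ and $\chi$ from Lemma \ref{lem:separating}, and let $\cM=\cM_\chi$. For $1<p<2$, Theorem \ref{thm:T} gives $\lambda=\sup_d\|T\|_{p,M_d}<1$. Consider the block diagonal operator
\[
S=\bigoplus_{m\ge1}m\,T^{\otimes m}:\ \Big(\bigoplus_mL_p(V^m)\Big)_p\longrightarrow\Big(\bigoplus_mL_p(\Omega^m)\Big)_p .
\]
After rescaling coordinates, both spaces are $\ell_p$. By Lemma \ref{lem:power} a), the norm of $S\otimes\mathrm{Id}$ on $\ell_p(S_p)$ is at most $\sup_mm\lambda^m<\infty$. On the other hand, $\cM$ contains $\cN_\chi^{\vot m}$. Testing on $e^{\otimes m}$ and using \eqref{eq:extremal}, we see that the $m$-th block has norm at least $m$ on $L_p(\cM)$-valued functions. For $p>2$, use $T^*$ and $U$ in place of $T$ and $e$.
\end{proof}

To pass to tensors, let $V$ and $\Omega$ be any finite sets with weights $\nu$ and $\mu$, where $\mu$ is a probability measure. For a matrix $S:\C^\Omega\to\C^V$ put
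\[
\phi_v=\sum_{\omega\in\Omega}S(v,\omega)f_\omega,\qquad
w_S=\sum_{v\in V}\nu(v)^{1/2}\,\delta_v\otimes\phi_v\otimes\phi_v\ \in\ C\otimes\ell_1^{|\Omega|}\otimes\ell_1^{|\Omega|},
\]
where $(\delta_v)$ are orthonormal column vectors.

\begin{lemma}\label{lem:min}
We have $\|w_S\|_{\min}\le\sup_d\|S\|_{4,M_d}^2$.
\end{lemma}

\begin{proof}
Let $U,U':\Omega\to M_d$ take contractive values, and let $Y=SU$ and $Z=SU'$. We have to bound $\sum_v\nu(v)\|(Y_v\otimes Z_v)\psi\|^2$ for a unit vector $\psi\in\C^d\otimes\C^d$. Work in Schmidt bases for $\psi$, and let $h$ be the diagonal matrix of Schmidt coefficients. With unnormalized Schatten norms,
\[
\|(Y_v\otimes Z_v)\psi\|^2=\operatorname{Tr}\Big(h^{1/2}|Y_v|^2h^{1/2}\,\big(h^{1/2}|Z_v|^2h^{1/2}\big)^{t}\Big)\le\|Y_vh^{1/2}\|_4^2\,\|Z_vh^{1/2}\|_4^2 .
\]
Now $Yh^{1/2}=S(Uh^{1/2})$ and $\|U(\omega)h^{1/2}\|_4\le1$ for all $\omega$. Hence $\sum_v\nu(v)\|Y_vh^{1/2}\|_4^4\le\|S\|_{4,M_d}^4$, and likewise for $Z$. By the Cauchy--Schwarz inequality, the sum to be bounded is at most $\|S\|_{4,M_d}^4$.
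\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tensor}]
Given a system $H$, let $w_m$ be the tensor of the matrix $(T^*)^{\otimes m}$. If $\df_{M_d}(H)\ge\eta>0$ for all $d$, then Lemmas \ref{lem:four}, \ref{lem:power} a) and \ref{lem:min} give
\begin{equation}\label{eq:small}
\|w_m\|_{\min}\le(1-\kappa\eta^2/100)^{m/2}.
\end{equation}
If $H$ has a solution $e$ in $\cN$, substitute for the two bases the left and the right multiplications by the unitaries $U^{\otimes m}(\omega)$ on $L_2(\cN^{\vot m})$. By \eqref{eq:extremal}, $\phi_v$ becomes multiplication by the projection $e^{\otimes m}(v)$. Evaluating at the unit vector $1$, we find
\begin{equation}\label{eq:large}
\|w_m\|_{\max}^2\ge\sum_{v\in V^m}\nu^{\otimes m}(v)\,\tau\big(e^{\otimes m}(v)\big)=1 .
\end{equation}
If $\cN$ is a matrix algebra, the same substitution shows that $\|w_m\|_{\min}\ge1$.

For the system of Lemma \ref{lem:separating}, both \eqref{eq:small} and \eqref{eq:large} hold. Taking the largest $m$ with $|\Omega|^m\le n$ proves the first assertion.

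For the second, given $K\ge1$ and a Turing machine $\mathsf T$, compute the system and the number $\eta$ attached to $G_{\mathsf T}$. Then compute an even $m$ for which the right side of \eqref{eq:small} is less than $1/K$. We have $\|w_m\|_{\min}\ge1$ if $\mathsf T$ halts, and $\|w_m\|_{\min}<1/K$ otherwise. Each weight $\nu^{\otimes m}(v)$ equals $n_v|\cE|^{-m}$ with $n_v\in\N$. Replacing the row $v$ by $n_v$ rows with coefficient $|\cE|^{-m/2}$ makes the tensor rational and preserves its norm. An algorithm as in the statement would therefore decide the halting problem.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

Theorem \ref{thm:main} is the conjunction of the next two statements. The first is analytic and the second recursion-theoretic.

\begin{theorem}\label{thm:pair}
Let $\cM$ be a $\mathrm{II}_1$ factor with separable predual such that $\cM\vot\cM\cong\cM$, and let $\cQ$ be a tracial algebra. Suppose that some system $H$ has a solution in $\cM$ and that $\df_{\cQ}(H)>0$. Then assertions \textup{a)--d)} of Theorem \ref{thm:main} hold with $\cM$ and $\cQ$ in place of $\cM_s$ and $\cM_t$.
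\end{theorem}

\begin{theorem}\label{thm:family}
There are characters $\chi_s\in\mathcal X$, $s\in\{0,1\}^{\N}$, such that for all $s\ne t$ some system is solved by $\chi_s$ and has positive defect in $\cM_{\chi_t}$.
\end{theorem}

Theorem \ref{thm:T} gives no gain at $p=1$. To obtain one, we restrict $R$ to the subspace
\[
Z=\Big\{x\in\C^V:\ \sum_{v\in E}x_v\ \text{does not depend on }E\in\cE\Big\}.
\]

\begin{lemma}\label{lem:one}
If $\df_{\cQ}(H)>0$, there is $\lambda<1$ such that
\[
\|Rx\|_{L_1(\Omega;L_1(\cQ))}\le\lambda\|x\|_{L_1(V;L_1(\cQ))}\qquad\text{for all }x\in Z\otimes L_1(\cQ).
\]
\end{lemma}

\begin{proof}
Otherwise there is a sequence of such $x$ with $\|x\|=1$ and $\|Rx\|\to1$. We suppress its index. Let $x_0$ be the common value of $\sum_{v\in E}x_v$. The numbers
\begin{equation}\label{eq:triangle}
\sum_{v\in E}\|x_v\|_1-\Big\|\sum_{v\in E}\eps_vx_v\Big\|_1,\qquad(E,\eps)\in\Omega,
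\end{equation}
are nonnegative and their mean tends to $0$, so each of them tends to $0$. Taking $\eps=\mathbf1$ and averaging over $E$, we get $\|x_0\|_1\to1$.

Multiplying all the $x_v$ on the left by one unitary, we may assume that $x_0\ge0$. Then \eqref{eq:triangle} with $\eps=\mathbf1$ equals $\sum_{v\in E}(\|x_v\|_1-\operatorname{Re}\tau(x_v))$, and each summand tends to $0$. Write $x_v=u_vk_v^2$, with $u_v$ unitary and $k_v=|x_v|^{1/2}$. Then
\begin{equation}\label{eq:positive}
\|x_v-k_v^2\|_1^2\le\|(u_v-1)k_v\|_2^2\,\|k_v\|_2^2=2\big(\|x_v\|_1-\operatorname{Re}\tau(x_v)\big)\|x_v\|_1\longrightarrow0 .
\end{equation}

Let $v\ne v'$ lie in one edge, and put $k=k_v$, $l=k_{v'}$ and $b=\|k\|_2^2+\|l\|_2^2$. The numbers $b$ are bounded. Using \eqref{eq:triangle} with $\eps_v=-\eps_{v'}$, the triangle inequality and \eqref{eq:positive}, we get $b-\|k^2-l^2\|_1\to0$. Choose a unitary $u$ with $\tau(klu)=\|kl\|_1$. From the identity
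\[
2(k^2-l^2)=(k-lu)(k+lu)^*+(k+lu)(k-lu)^*
\]
we obtain
\[
\|k^2-l^2\|_1^2\le\|k-lu\|_2^2\,\|k+lu\|_2^2=b^2-4\|kl\|_1^2 .
\]
Hence $\|k_vk_{v'}\|_1\to0$, and in particular $\tau(k_vk_{v'})\to0$. Together with \eqref{eq:positive} and the Powers--St{\o}rmer inequality, this gives
\[
\Big\|x_0^{1/2}-\sum_{v\in E}k_v\Big\|_2^2\le\Big\|x_0-\Big(\sum_{v\in E}k_v\Big)^2\Big\|_1\longrightarrow0
\]
for every edge $E$. Since $\|x_0^{1/2}\|_2\to1$, we conclude that $\df_{\cQ}(H)=0$.
\end{proof}

Two more lemmas will allow us to change the exponent. The first is a classical separation argument; compare \cite{He}. The second is a form of Shneiberg's stability argument \cite{Sh}. In both, finite sets carry the counting measure.

\begin{lemma}\label{lem:HB}
Let $1\le r<\infty$, and suppose that $X$ is not finitely representable in $\ell_r(Y)$. Then there are scalar matrices $A,B$ with $k$ columns, $B$ injective, and $x\in X^k$, such that
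\[
\|Az\|_{\ell_r(Y)}\le\|Bz\|_{\ell_r(Y)}\quad(z\in Y^k),\qquad\|Ax\|_{\ell_r(X)}>\|Bx\|_{\ell_r(X)}>0 .
\]
\end{lemma}

\begin{proof}
Let $F\subset X$ have a basis $x_1,\dots,x_k$ and satisfy $c_{\ell_r(Y)}(F)>1$. Let $\Sigma$ be a finite $\epsilon$-net of the unit sphere of $F$. A linear map $u$ with $|\|uf\|-1|\le\epsilon$ for all $f\in\Sigma$ has distortion $1+O(\epsilon)$. So, for small $\epsilon$, the constant vector $1\in\mathbb R^\Sigma$ lies outside the closure of
\[
\big\{(\|uf\|^r)_{f\in\Sigma}\ :\ u:F\to\ell_r(Y)\text{ linear}\big\}.
\]
Taking direct sums shows that this set is a convex cone. Hence there are real numbers $c_f$ with $\sum_fc_f\|uf\|^r\le0<\sum_fc_f$ for all $u$. Take the coordinate vectors of $|c_f|^{1/r}f$ as rows of $A$ when $c_f>0$, and as rows of $B$ when $c_f<0$. Finally, append to $B$ the rows of a sufficiently small positive multiple of the identity.
\end{proof}

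\begin{lemma}\label{lem:stable}
Write $\|\cdot\|_r$ for the norm of $\ell_r(L_r(\cQ))$. Let $1<r<\infty$, and let $A,B$ be scalar matrices with $k$ columns, $B$ injective, such that $\|Az\|_r\le\|Bz\|_r$ for all $z\in L_r(\cQ)^k$. Given $\lambda>1$, for every $r_1$ close enough to $r$ we have $\|Az\|_{r_1}\le\lambda\|Bz\|_{r_1}$ for all $z\in L_{r_1}(\cQ)^k$.
\end{lemma}

\begin{proof}
Put $\theta=1/r$ and $\theta_1=1/r_1$. Let $\varphi$ map the strip $0<\operatorname{Re}\zeta<1$ conformally onto the disc, with $\varphi(\theta)=0$. The pseudohyperbolic distance $\rho=|\varphi(\theta_1)|$ is symmetric in $\theta,\theta_1$ and tends to $0$ as $r_1\to r$. Every $G$ in the Calder\'on space of the couple $(\ell_\infty^n(\cQ),\ell_1^n(L_1(\cQ)))$ satisfies
\begin{equation}\label{eq:schwarz}
\big|\,\|G(\theta_1)\|_{r_1}-\|G(\theta)\|_r\,\big|\le2\rho\|G\| .
\end{equation}
Indeed, choose $G_1$ with $G_1(\theta)=G(\theta)$ and $\|G_1\|$ arbitrarily close to $\|G(\theta)\|_r$. Then $G=G_1+\varphi G_2$ with $\|G_2\|=\|G-G_1\|$. Evaluating at $\theta_1$ gives one of the two inequalities, and the other follows by symmetry.

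Let $L$ be a left inverse of $B$, and suppose that $\|Bz\|_{r_1}<1$. Choose $G$ with $\|G\|<1$ and $G(\theta_1)=Bz$. Applying \eqref{eq:schwarz} to $ALG$ and $BLG$, we get
\[
\|Az\|_{r_1}\le\|ALG(\theta)\|_r+O(\rho)\le\|BLG(\theta)\|_r+O(\rho)\le\|Bz\|_{r_1}+O(\rho),
\]
with constants depending only on $A$, $B$ and $L$. The lemma follows by homogeneity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pair}]
Let $e$ be a solution of $H$ in $\cM$, and let $U=Re$. Put $X=L_p(\cM)$ and $Y_r=\ell_r(L_r(\cQ))$. Note that $X$ is isometric to $L_p(\cM^{\vot m})$ for every $m$.

\emph{Assertion} b). We apply Lemma \ref{lem:power} with $r=p$, $\beta=1$ and the following data.
\begin{itemize}
\item If $1<p<2$, take $A=T$, $B=\mathrm{Id}$ and $x=e$.
\item If $p>2$, take $A=T^*$, $B=\mathrm{Id}$ and $x=U$.
\item If $p=1$, let $B$ be a real matrix whose columns form a basis of $Z$, let $A=RB$, and define $x$ by $Bx=e$.
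\end{itemize}
By Theorem \ref{thm:T} and Lemma \ref{lem:one}, the hypothesis holds in $L_p(\cQ)$ with some $\lambda<1$. Summing $p$-th powers, it also holds in $Y_p$. By \eqref{eq:extremal}, $\|Ax\|=\|Bx\|=1$. So $X$ has subspaces $F_m$ with
\begin{equation}\label{eq:distortion}
\dim F_m\le k^m,\qquad c_{L_p(\cQ)}(F_m)\ge c_{Y_p}(F_m)\ge\lambda^{-m},
\end{equation}
and b) follows.

\emph{Assertion} c). For $p>1$, the matrix $A^{\otimes m}$ has norm at most $\lambda^m$ on $L_p(\cQ)$-valued functions, and norm at least $1$ on $X$-valued functions. The norm of a finite matrix on vector-valued $L_p$ does not increase when the space of values is replaced by an ultrapower, a quotient or a subspace. Under an isomorphism it changes by at most the distortion. Letting $m\to\infty$ proves c).

\emph{Assertion} d). A bounded linear surjection $\cQ\to\cM$ would give an isomorphic embedding of $L_1(\cM)\subset\cM^*$ into $\cQ^*=L_1(\cQ)^{**}$. By local reflexivity, the latter is finitely representable in $L_1(\cQ)$. This contradicts \eqref{eq:distortion} for $p=1$.

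\emph{Assertion} a). Let $\Gamma$ be the set of $r\in[1,\infty)$ for which $X$ is crudely finitely representable in $Y_r$. We know from \eqref{eq:distortion} that $p\notin\Gamma$, and we show that $\Gamma$ is empty. Fix a free ultrafilter $\mathcal U$ on $\N$. Applying Theorem \ref{thm:Lp} a) to $\ell_\infty\vot\cQ$, we find a von Neumann algebra $\mathcal P$ with $(Y_r)_{\mathcal U}=L_r(\mathcal P)$ for all $1\le r<\infty$. Since $X$ is separable, $r\in\Gamma$ if and only if $X$ embeds isomorphically into $L_r(\mathcal P)$. As $X$ contains $\ell_p$, type and cotype show that
\[
\min(r,2)\le p\le\max(r,2)\qquad(r\in\Gamma).
\]

Suppose that $p>2$ and $r\in\Gamma$. Then $r>p$, and $\ell_p$ embeds into $L_r(\mathcal P)$. This contradicts Theorem \ref{thm:Lp} b), because $\ell_p$ is not Hilbertian and does not contain $\ell_r$.

Suppose that $p<2$, so that $\Gamma\subset[1,p)$. We first claim that $\Gamma$ has no largest element. Let $r\in\Gamma$. A copy of the separable space $X$ in $L_r(\mathcal P)$ lies in $L_r(f\mathcal Pf)$ for some $\sigma$-finite projection $f$. It does not contain $\ell_r$, since it has type $p>r$. By Theorem \ref{thm:Lp} c), $X$ embeds into $L_{r_1}(f\mathcal Pf)\subset L_{r_1}(\mathcal P)$ for some $r_1>r$. This proves the claim.

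If $\Gamma$ is nonempty, it follows that $r=\sup\Gamma$ satisfies $1<r\le p$ and $r\notin\Gamma$. Take $A$, $B$ and $x$ from Lemma \ref{lem:HB} with $Y=L_r(\cQ)$, and choose
\[
1<\lambda<\beta<\|Ax\|_{\ell_r(X)}/\|Bx\|_{\ell_r(X)} .
\]
For $r_1$ close to $r$, we have $\|Ax\|_{\ell_{r_1}(X)}\ge\beta\|Bx\|_{\ell_{r_1}(X)}$ by continuity. By Lemma \ref{lem:stable}, we also have $\|Az\|\le\lambda\|Bz\|$ in $\ell_{r_1}(L_{r_1}(\cQ))$, and hence in $\ell_{r_1}(Y_{r_1})$. Lemma \ref{lem:power} b) now shows that $r_1\notin\Gamma$. So $\Gamma$ misses a neighbourhood of its supremum, which is absurd.
\end{proof}

We turn to the construction of the family. For a system $H$ and a rational $\eta>0$, put
\[
D(H,\eta)=\{\chi\in\mathcal X:\ \df_{\cM_\chi}(H)\ge\eta\}.
\]

\begin{lemma}\label{lem:closed}
The set $D(H,\eta)$ is effectively closed, uniformly in $H$ and $\eta$.
\end{lemma}

\begin{proof}
Let $\mathcal D$ be the group algebra over $\mathbb Q(i)$ of $\bigoplus_{\N}(\Lambda*\mathbb F_2)$. For every $\chi$ there is a natural $*$-homomorphism $\pi_\chi:\mathcal D\to\cM_\chi$ with weakly dense range. For $b\in\mathcal D$, the number $\tau(\pi_\chi(b))$ is a polynomial over $\mathbb Q(i)$ in finitely many values of $\chi$. This polynomial can be computed from $b$, using the recursion for mixed moments of free variables and the multiplicativity of the tensor product trace.

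By Kaplansky's theorem, the elements $\pi_\chi(b^*b)$ are dense in $L_2(\cM_\chi)_+$. Hence $\df_{\cM_\chi}(H)<\eta$ if and only if there are $b,b_v\in\mathcal D$ such that $h=\pi_\chi(b^*b)$ and $k_v=\pi_\chi(b_v^*b_v)$ satisfy
\[
\Big\|h-\sum_{v\in E}k_v\Big\|_2^2<\eta^2\|h\|_2^2,\qquad\tau(k_vk_{v'})<\eta\|h\|_2^2
\]
for all edges $E$ and all distinct $v,v'\in E$. For each choice of $b$ and $(b_v)$, the negation of this finite list of inequalities is a condition on $\chi$ which we can compute.
\end{proof}

Fix two disjoint r.e.\ sets $W_0,W_1\subset\N$ which are recursively inseparable, that is, no decidable set contains $W_0$ and misses $W_1$. For $n\in\N$ and $i\in\{0,1\}$, apply Theorem \ref{thm:mip} b) and Lemma \ref{lem:system} to a machine which halts exactly when $n\in W_i$. We obtain computable sequences of systems $H_n^i$ and rationals $\eta_n^i>0$ such that
\begin{align}
n\notin W_i&\ \Longrightarrow\ H_n^i\text{ has a solution in some tracial algebra},\label{eq:yes}\\
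n\in W_i&\ \Longrightarrow\ D(H_n^i,\eta_n^i)=\mathcal X.\label{eq:no}
\end{align}
We rename the variables computably, so that these systems use pairwise disjoint sets of natural numbers. Let $K_*$ be the set of characters which, for every $n$, solve at least one of $H_n^0$ and $H_n^1$. By \eqref{eq:solves}, it is effectively closed.

The set $K_*$ is nonempty. Indeed, $W_0$ and $W_1$ are disjoint, so by \eqref{eq:yes} we can choose for each $n$ a solution of one of the two systems. Place these solutions in the tensor product of their algebras, and send the remaining generators of $\Lambda$ to $1$. The trace then gives a character in $K_*$.

\begin{lemma}\label{lem:split}
Let $K,K'\subset K_*$ be nonempty and effectively closed. Then there are nonempty effectively closed sets $L\subset K$ and $L'\subset K'$, and a system $H$, such that every $\chi\in L$ solves $H$ and $\df_{\cM_\chi}(H)>0$ for every $\chi\in L'$.
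\end{lemma}

\begin{proof}
For $i=0,1$ let
\[
J_i=\{n:\ K'\cap D(H_n^i,\eta_n^i)=\emptyset\}.
\]
These sets are r.e.\ by Lemmas \ref{lem:empty} and \ref{lem:closed}, and $J_i\cap W_i=\emptyset$ by \eqref{eq:no}. Suppose that $J_0\cup J_1=\N$. Enumerate both sets, alternating between them. The integers which appear first in $J_1$ then form a decidable set which contains $W_0$ and misses $W_1$. This is impossible.

So there is an $n$ for which $K'$ meets both $D(H_n^0,\eta_n^0)$ and $D(H_n^1,\eta_n^1)$. Since $\emptyset\neq K\subset K_*$, there is an $i$ such that some character in $K$ solves $H=H_n^i$. Let $L$ be the set of all such characters, and let $L'=K'\cap D(H_n^i,\eta_n^i)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:family}]
We construct nonempty effectively closed sets $K_\sigma$, indexed by finite binary strings, starting with $K_*$ for the empty string. Given the sets for strings of length $m$, first put $K_{\sigma0}=K_{\sigma1}=K_\sigma$. Then go through the finitely many ordered pairs of distinct strings of length $m+1$, and each time shrink the two corresponding sets by Lemma \ref{lem:split}. The conclusion of that lemma survives further shrinking.

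For $s\in\{0,1\}^{\N}$, compactness lets us choose $\chi_s\in\bigcap_mK_{s|m}$. If $s\ne t$, then $s|m\ne t|m$ for some $m$. The system used for this ordered pair is solved by $\chi_s$ and has positive defect in $\cM_{\chi_t}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $\cM_s=\cM_{\chi_s}$, with $\chi_s$ as in Theorem \ref{thm:family}, and apply Theorem \ref{thm:pair} to each ordered pair.
\end{proof}

\begin{remark}
Lin's theorem enters only through Theorem \ref{thm:family}. The system of Lemma \ref{lem:separating} has positive defect in $\mathcal R$, by density. So Theorem \ref{thm:pair} already separates the factor of Theorem \ref{thm:fubini} from all the Schatten classes $S_q$, $q<\infty$. For $p=q=1$ one can start from any $\mathrm{II}_1$ factor $\cN$ with separable predual which is not Connes embeddable, for instance one obtained from the groups of \cite{ALT}. Theorem \ref{thm:Ki} and Lemmas \ref{lem:HB} and \ref{lem:power} show that $L_1(\cN^{\vot\infty})$ is not crudely finitely representable in $S_1$.
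\end{remark}

\begin{remark}
The matrices in the proof of assertion b) are real, so \eqref{eq:distortion} also holds for real-linear embeddings. By Ribe's theorem \cite{Ri}, uniformly homeomorphic Banach spaces are crudely finitely representable in each other. Hence, for each finite $p\ne2$, the spaces $L_p(\cM_s)$ are pairwise not uniformly homeomorphic.
\end{remark}

\begin{remark}
The exponents $\delta$ which we obtain are very small, and we do not know the optimal ones. Nor do we know whether Theorem \ref{thm:main} c) remains true with $L_q(\cM_t)$, for arbitrary $1<q<\infty$, in place of $L_p(\cM_t)$.
\end{remark}

\end{document}
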